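\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{obstruction}[theorem]{Sliceness obstruction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\TQ}{\Theta^3_{\Q}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Ctop}{\mathcal{C}^{\mathrm{top}}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Char}{\operatorname{Char}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}
\title{Unique factorization of sliceness obstructions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the correction term obstruction to bounding a rational homology ball is the vanishing of a homomorphism from the rational homology cobordism group onto $\Z^\infty\oplus(\Z/2)^\infty$. It follows that lens spaces generate a direct summand of this group, and that 2-bridge knots generate a direct summand of the smooth concordance group. Applied to Casson-Gordon invariants, the same argument gives an infinite rank summand of the topological concordance group consisting of algebraically slice knots.
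\end{abstract}
\maketitle

\section{Introduction}
A knot in $S^3$ is {\em slice} if it is the boundary of a smooth disk in $D^4$, and knots modulo slice knots form the concordance group $\C$. Likewise, oriented rational homology 3-spheres modulo the boundaries of smooth rational homology balls form a group $\TQ$. Sending a knot $K$ to its 2-fold branched cover $Y_K$ defines a homomorphism $\C\to\TQ$. A standard way to prove that an element of either group is nonzero uses the correction terms $d(Y,\s)$ of Ozsv\'ath and Szab\'o \cite{os1}:
\vskip2mm
{\bf Correction term obstruction.} If $Y$ bounds a rational homology ball, then $d(Y,\cdot)$ vanishes on some orbit in $Spin^c(Y)$ of some subgroup $H\subset H^2(Y;\Z)$ with $|H|^2=|H^2(Y;\Z)|$.
\vskip2mm
\noindent We call $Y$ {\em unobstructed} if such a subgroup and orbit exist.

Greene and Jabuka \cite{gj} combined this obstruction with Donaldson's theorem to prove the slice-ribbon conjecture for the odd pretzel knots $P(p,q,r)$, and to find their concordance orders. The second task shows the weakness of the method. The subgroup $H$ is not known in advance, and for a sum of $n$ manifolds the number of candidates grows rapidly with $n$. Jabuka and Naik \cite{jn} examined the case $n=4$ for a number of knots. Grigsby, Ruberman and Strle \cite{grs} extracted invariants that handle all $n$ at once under hypotheses on $H_1(Y_K;\Z)$; see also \cite{levine}. Livingston and Naik \cite{ln1,ln2} had earlier faced the same difficulty with Casson-Gordon invariants. The correction term of the spin structure does give a homomorphism on $\C$ \cite{mo}, but it discards all the other correction terms and is not defined on $\TQ$.

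Our main result removes this difficulty for all rational homology spheres. Exponents $\infty$ denote countably infinite direct sums.

\begin{theorem}\label{main}
Whether $Y$ is unobstructed depends only on its class in $\TQ$. The unobstructed classes form a subgroup $\N$, and
$$\TQ/\N\;\cong\;\Z^\infty\oplus(\Z/2)^\infty .$$
In particular $\TQ$ has a direct summand isomorphic to $\Z^\infty$.
\end{theorem}

For the integral homology cobordism group, a $\Z$ summand was found by Fr\o yshov \cite{froyshov} and a $\Z^\infty$ summand by Dai, Hom, Stoffregen and Truong \cite{dhst}. We know of no earlier construction of a nonzero homomorphism $\TQ\to\Z$.

\begin{corollary}\label{orders}
Let $Y$ be a rational homology sphere.
\begin{enumerate}
\item If $\#^nY$ is unobstructed for some $n\ge1$, then so is $Y\#Y$. If $n$ is odd, then so is $Y$.
\item If the class of $Y$ is divisible in $\TQ$ by every power of $2$, then $Y$ is unobstructed.
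\item If $|H_1(Y;\Z)|$ is not a sum of two squares, then $Y$ has infinite order in $\TQ$.
\end{enumerate}
\end{corollary}
\begin{proof}
In $\Z^\infty\oplus(\Z/2)^\infty$ every torsion element is killed by $2$, and only $0$ is divisible by every power of $2$. This gives (1) and (2). In (3), some prime $p\equiv3\pmod 4$ divides $|H_1(Y;\Z)|$ to an odd power. The $p$-primary part of the linking form is then Witt equivalent to a form on $\Z/p$, which has order $4$ in the Witt group. So the linking form of $Y\#Y$ has no metabolizer, and $Y\#Y$ is not unobstructed (see section \ref{floer}). Now apply (1).
\end{proof}

Thus, whenever the obstruction proves that a knot has infinite order, a single test on $K\#K$ already does so.

The homomorphisms behind theorem \ref{main} are explicit. We show that the function $d(Y,\cdot)$, after a simple reduction, is a sum of {\em prime} functions, and that the signed number of times each prime occurs is a cobordism invariant. For double covers of many alternating links we can identify the primes. Following Aceto, Celoria and Park \cite{acp}, call a lens space {\em reduced} if it bounds no rational homology ball and is not, with either orientation, of the form $L(m^2n,mnk+1)$ with $n\ge2$, $m>k>0$ and $\gcd(m,k)=1$. By Lisca's classification \cite{lisca1,lisca2}, the reduced lens spaces generate the same subgroup of $\TQ$ as all lens spaces do \cite[Proposition 2.5]{acp}.

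\begin{theorem}\label{summand}
Consider the reduced lens spaces together with the manifolds $Y_L$, where $L$ is a prime alternating link of square-free determinant. Let $\mathcal B$ contain one oriented manifold from each of their unoriented diffeomorphism types. Then $\mathcal B$ generates a direct summand of $\TQ$, and this summand is the direct sum of the cyclic groups generated by the members of $\mathcal B$. A member has order $2$ if it has an orientation-reversing self-diffeomorphism, and infinite order otherwise.
\end{theorem}

The independence of the reduced lens spaces among themselves is due to Lisca. What is new for them is that they split off from all of $\TQ$.

\begin{corollary}\label{knots}
The 2-bridge knots generate a direct summand of $\C$. Moreover, let $\{K_i\}$ be a family of prime alternating knots of square-free determinant such that no $K_i$ is a mutant of another member, or of the mirror image of any member. Then $\{K_i\}$ is a basis of a free direct summand of $\C$.
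\end{corollary}
\begin{proof}
By \cite[Theorem 1.1 and Proposition 2.7]{acp}, the map $\C\to\TQ$ carries the subgroup generated by 2-bridge knots isomorphically onto the subgroup generated by reduced lens spaces of odd order. By Greene's theorem (theorem \ref{alt} below), it carries the $K_i$, up to sign, to distinct members of $\mathcal B$ of infinite order. In both cases a subgroup of $\C$ maps isomorphically onto a direct summand of $\TQ$, and is therefore a retract of $\C$.
\end{proof}

The factorization theorem is purely algebraic, so it also applies to the invariants of Casson and Gordon \cite{cg}. Let $\Ctop$ be the topological, locally flat, concordance group.

\begin{theorem}\label{top}
The group $\Ctop$ has a direct summand isomorphic to $\Z^\infty$ which consists of algebraically slice knots.
\end{theorem}

Jiang \cite{jiang} proved that the algebraically slice knots contain a subgroup of infinite rank, and Livingston \cite{liv} used the $\tau$ invariant to split off a copy of $\Z$ in the smooth category. In the topological category we know of no earlier homomorphism $\Ctop\to\Z$ that is nonzero on an algebraically slice knot.

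\begin{remark}
Packaging a sliceness obstruction into a Witt-type group is an idea of Gilmer \cite{gilmer}. The new step here is to determine the structure of such a group. It rests on the linear independence of characters, used much as in the proof of the MacWilliams extension theorem for linear codes by Ward and Wood \cite{ww}. The lattice gluing in section \ref{lattinput} follows Greene \cite{greene}.
\end{remark}

Section \ref{prelims} sets up the algebra and collects the results we quote about lattices, correction terms and Casson-Gordon invariants. Section \ref{proofs} contains the proofs. Its first subsection establishes the factorization theorem, and the other three deduce theorems \ref{main}, \ref{summand} and \ref{top} in turn.

\section{Preliminaries}\label{prelims}

\subsection{Profiles}\label{profiles}
Let $A$ be a finite abelian group with a nonsingular symmetric bilinear form $\lambda:A\times A\to\Q/\Z$. Subgroups satisfy $|B||B^\perp|=|A|$, $B^{\perp\perp}=B$ and $(B\cap B')^\perp=B^\perp+B'^\perp$. We call $B$ {\em isotropic} if $B\subset B^\perp$, and a {\em metabolizer} if $B=B^\perp$.

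A {\em profile} over $(A,\lambda)$ is a triple $X=(S,q,f)$. Here $S$ is a set with a free transitive action of $A$, the function $f:S\to\Q$ is arbitrary, and $q:S\to\Q/\Z$ satisfies
\begin{equation}\label{quad}
q(s+a+b)-q(s+a)-q(s+b)+q(s)=\lambda(a,b)
\end{equation}
for all $s\in S$ and $a,b\in A$. We set
$$-X=(S,-q,-f),\qquad X_1\oplus X_2=(S_1\times S_2,\;q_1+q_2,\;f_1+f_2).$$
An {\em isomorphism} of profiles is a bijection which is equivariant with respect to an isomorphism of the groups and preserves $q$ and $f$. If it only preserves $q$ and $f$ up to additive constants, we call it a {\em similarity} and write $X\sim X'$. A similarity preserves $\lambda$.

A profile is {\em null} if $q$ and $f$ both vanish on an orbit $T$ of a subgroup $H$ with $|H|^2=|A|$. By \eqref{quad} such an $H$ is isotropic, hence a metabolizer.

\begin{lemma}\label{orbit}
If $I\subset A$ is isotropic, then
$$S_I=\{s\in S\,|\,q(s+i)=q(s)\mbox{ for all }i\in I\}$$
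is a single orbit of $I^\perp$.
\end{lemma}
\begin{proof}
By \eqref{quad}, $\phi_s(i)=q(s+i)-q(s)$ is a homomorphism $I\to\Q/\Z$, and $\phi_{s+a}=\phi_s+\lambda(a,\cdot)$. The map $A\to\operatorname{Hom}(I,\Q/\Z)$ given by $\lambda$ is onto, with kernel $I^\perp$.
\end{proof}

Call an isotropic subgroup $I$ {\em removable} if $f(s+i)=f(s)$ for all $s\in S_I$ and $i\in I$. In that case $q$ and $f$ descend to $S_I/I$ and define a profile $X/I$ over $I^\perp/I$.

\begin{lemma}\label{project}
Suppose that $X_1\oplus X_2$ is null, with metabolizer $H$ and orbit $T$. Then $I=H\cap A_1$ is removable for $X_1$, and $T$ projects onto $(S_1)_I$.
\end{lemma}
\begin{proof}
The orthogonal complement in $A_1$ of the projection of $H$ is $H^\perp\cap A_1=I$. So $H$ projects onto $I^\perp$, and $T$ projects onto an orbit of $I^\perp$. Translation by $I$ preserves $T$ and fixes the second coordinate, so $q_1$ and $f_1$ are $I$-invariant on this orbit. By lemma \ref{orbit} the orbit is $(S_1)_I$.
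\end{proof}

Say that $X$ and $X'$ are {\em equivalent} if $X\oplus-X'$ is null.

\begin{lemma}\label{group}
This is an equivalence relation. Its classes form an abelian group $\PP$ under $\oplus$, and $X$ represents $0$ precisely when it is null. If $I$ is removable, then $X$ is equivalent to $X/I$.
\end{lemma}
\begin{proof}
Sums and negatives of null profiles are null, and the diagonal shows that $X\oplus-X$ is null. The first two assertions therefore follow from cancellation: if $X\oplus N$ and $N$ are null, then so is $X$.

To prove this, let $(H,T)$ and $(H',T')$ exhibit $X\oplus N$ and $N$ as null, and put $I=H\cap A_N$. By lemma \ref{project}, $T$ projects onto the $I^\perp$-orbit $(S_N)_I$. Both this orbit and the $H'$-orbit $T'$ lie in $(S_N)_{I\cap H'}$, which is one orbit of $I^\perp+H'$. Hence they meet, and
$$T''=\{s\,|\,(s,t)\in T\mbox{ for some }t\in T'\}$$
is nonempty. It is an orbit of $H''=\{a\,|\,(a,b)\in H\mbox{ for some }b\in H'\}$, and the functions $q$ and $f$ of $X$ vanish on it. An element $a$ is orthogonal to $H''$ exactly when $(a,0)$ lies in
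$$\big(H\cap(A_X\oplus H')\big)^\perp=H+(0\oplus H'),$$
that is, when $a\in H''$. So $H''$ is a metabolizer.

For the last assertion, use the orbit $\{(s,[s])\,|\,s\in S_I\}$ in $X\oplus-(X/I)$. It has $|I^\perp|$ elements, and $|I^\perp|^2=|A||I^\perp/I|$.
\end{proof}

Note that the one-point profiles form a subgroup of $\PP$ isomorphic to $\Q/\Z\oplus\Q$.

\subsection{Lattices}\label{lattices}
Let $\Lambda$ be a nondegenerate integral lattice of rank $n$ and signature $\sigma$. Write $\Char(\Lambda)$ for the set of $\xi\in\Lambda^*$ with $\xi\cdot v\equiv v\cdot v\pmod 2$ for all $v\in\Lambda$. The group $A_\Lambda=\Lambda^*/\Lambda$ acts freely and transitively on $S_\Lambda=\Char(\Lambda)/2\Lambda$ by $\xi\mapsto\xi+2x$. The function
$$q_\Lambda[\xi]=\frac{\xi\cdot\xi-\sigma}{8}\in\Q/\Z$$
satisfies \eqref{quad} with $\lambda(x,y)=x\cdot y$. If $\Lambda$ is positive definite, put
$$d_\Lambda[\xi]=\min_{\xi'\in\xi+2\Lambda}\frac{\xi'\cdot\xi'-n}{4},\qquad X(\Lambda)=(S_\Lambda,q_\Lambda,d_\Lambda).$$
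Then $q_\Lambda\equiv d_\Lambda/2\pmod 1$, and $X(\Lambda_1\oplus\Lambda_2)\cong X(\Lambda_1)\oplus X(\Lambda_2)$.

We quote two facts about a unimodular lattice $U$. The function $q_U$ is zero, by van der Blij's lemma \cite{mh}. If $U$ is positive definite and $d_U\ge0$, then $U\cong\Z^n$, by Elkies' theorem \cite{elkies}.

\begin{lemma}\label{glue}
Suppose that $q_\Lambda$ is constant on an orbit $T$ of a subgroup $H$ with $|H|^2=|A_\Lambda|$, and let $U\subset\Lambda^*$ be the preimage of $H$.
\begin{enumerate}
\item The lattice $U$ is integral and unimodular, and $q_\Lambda=0$ on $T$.
\item If $\Lambda$ is positive definite and $d_\Lambda$ has the constant value $c$ on $T$, then $c\le0$. If $c=0$, then $U\cong\Z^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{quad}, $H$ is isotropic. So $U$ is integral, with determinant $\pm|A_\Lambda|/|H|^2=\pm1$. For $[\xi]\in T$ and $u\in U$ we have
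$$0=q_\Lambda[\xi+2u]-q_\Lambda[\xi]\equiv\tfrac12(\xi\cdot u+u\cdot u)\pmod 1.$$
Thus the preimage $\xi+2U$ of $T$ is $\Char(U)$. This gives (1). In (2) it gives $d_U=c$. If $c\ge0$, then $U\cong\Z^n$ and so $c=0$.
\end{proof}

If $\Lambda_1$ is an orthogonal summand of $\Lambda$, the definition of $U$ gives
\begin{equation}\label{primitive}
\big(U\cap(\Lambda_1\otimes\Q)\big)/\Lambda_1=H\cap A_{\Lambda_1}.
\end{equation}

\subsection{Correction terms and a first sliceness obstruction}\label{floer}
Let $Y$ be a rational homology sphere. We use the following properties of its correction terms, all from \cite{os1}. They add under connected sum and change sign under orientation reversal. They vanish on the spin$^c$-structures which extend over a rational homology ball bounded by $Y$; these form an orbit of a subgroup of $H^2(Y;\Z)$ of square root order. Finally, if $Y$ bounds a simply connected 4-manifold with intersection lattice $\Lambda$, then $Spin^c(Y)\cong S_\Lambda$ and
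\begin{equation}\label{rho}
d(Y,\cdot)/2\equiv q_\Lambda\pmod 1.
\end{equation}
Every $Y$ bounds such a manifold, so
$$X(Y)=\big(Spin^c(Y),\;d/2\bmod 1,\;d\big)$$
is a profile, whose form $\lambda$ is the linking form up to sign. It is null exactly when $Y$ is unobstructed. With lemma \ref{group}, we obtain:

\begin{obstruction}\label{hfobs}
The assignment $Y\mapsto X(Y)$ induces a homomorphism $\TQ\to\PP$, and the class of $Y$ lies in its kernel if and only if $Y$ is unobstructed.
\end{obstruction}

Now let $L$ be a link with a connected reduced alternating diagram having $n\ge1$ crossings. Its two Tait graphs have $n$ edges each, and have no loops or bridges. The {\em cut lattice} of such a graph is the group of integer-valued functions $\phi$ on the vertices modulo constants, with norm $\sum_{\text{edges }vw}(\phi(v)-\phi(w))^2$. We identify a vertex $v$ with its indicator function. The vertices then generate the lattice and satisfy
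\begin{equation}\label{trace}
\sum_v v=0,\qquad \sum_v v\cdot v=2n.
\end{equation}
The cut lattices of the two Tait graphs are the Goeritz lattices of the diagram. Their ranks add up to $n$. Neither has a vector of norm $1$, since there are no bridges.

\begin{theorem}[Ozsv\'ath-Szab\'o \cite{os2}, Greene \cite{greene}]\label{alt}
The two Goeritz lattices can be labeled $C$ and $F$ so that $X(Y_L)\cong X(C)\cong-X(F)$. For nonsplit alternating links $L$ and $L'$ the following are equivalent: $X(Y_L)\cong X(Y_{L'})$; the oriented manifolds $Y_L$ and $Y_{L'}$ are diffeomorphic; $L$ and $L'$ are mutants.
\end{theorem}

The first assertion is \cite[Theorem 3.4]{os2}, applied to $L$ and its mirror. The second is \cite[Theorem 1.1]{greene}.

\subsection{Casson-Gordon invariants and a second sliceness obstruction}\label{casson}
Fix an odd prime $p$. For a knot $K$, let $A_K$ be the $p$-primary part of $H_1(Y_K;\Z)$, with its linking form $\lk$. An element $a\in A_K$ determines a character $\lk(a,\cdot)$ of $p$-power order. Let $f_K(a)\in\Q$ be the Casson-Gordon signature $\sigma_1\tau$ of $K$ at this character \cite{cg}. The properties we need are these.
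\begin{enumerate}
\item[(i)] $f_K(0)=0$ and $f_{K\#K'}(a,a')=f_K(a)+f_{K'}(a')$ \cite{gilmer,lith}.
\item[(ii)] If $K$ is topologically slice, then $f_K$ vanishes on a metabolizer of $A_K$ (\cite{cg}, with \cite{fq} for the locally flat case).
\item[(iii)] Let $\eta$ be an unknot with linking number $0$ with a knot $R$, and let $K$ be the satellite obtained by tying a knot $J$ into the strands of $R$ passing through $\eta$. There is an isometry $A_K\cong A_R$ under which
$$f_K(a)=f_R(a)+2\sigma_J\big(e^{2\pi i\lk(a,\tilde\eta)}\big).$$
Here $\tilde\eta$ is a lift of $\eta$ to $Y_R$ and $\sigma_J$ is the Levine-Tristram signature \cite{lith}.
\end{enumerate}
Put $q_K(a)=\frac12\lk(a,a)$, dividing by $2$ in the $p$-primary part of $\Q/\Z$. Then $X_p(K)=(A_K,q_K,f_K)$ is a profile, and (i) and (ii) give:

\begin{obstruction}\label{cgobs}
The assignment $K\mapsto X_p(K)$ induces a homomorphism $\Ctop\to\PP$.
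\end{obstruction}

\section{Proofs of the theorems}\label{proofs}

\subsection{Input from character theory}\label{characters}
Call a profile {\em minimal} if it has no nonzero removable subgroup, and {\em flat} if $f$ is constant. Call it {\em prime} if it is minimal, is not flat, and is not isomorphic to a sum of two profiles over nonzero groups. For example, a profile over a group of prime order is either flat or prime.

By lemma \ref{group}, repeatedly passing from $X$ to $X/I$ leads to an equivalent minimal profile. A removable subgroup of a summand is removable in the sum, so summands of a minimal profile are minimal. Splitting as far as possible, we find that every profile is equivalent to one of the form
\begin{equation}\label{factor}
X_0\oplus X_1\oplus\dots\oplus X_n,\qquad X_0\mbox{ flat},\quad X_1,\dots,X_n\mbox{ prime},
\end{equation}
where $X_0$ may be a single point and $n$ may be $0$. We shall determine when such a sum is null.

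Given a profile $(S,q,f)$ and $x\in A$, define a complex-valued function on $S$ by
$$f^x(s)=\frac1{|A|}\sum_{a\in A}e^{-2\pi i\lambda(x,a)}f(s+a).$$
Then
\begin{equation}\label{eigen}
f=\sum_{x\in A}f^x,\qquad f^x(s+a)=e^{2\pi i\lambda(x,a)}f^x(s).
\end{equation}
Each $f^x$ is either identically zero or nowhere zero. Let $\Spec f$ be the set of nonzero $x\in A$ with $f^x\ne0$. It is empty exactly when the profile is flat.

\begin{lemma}\label{spectrum}
Let $X$ be prime, and let $B_1,\dots,B_r$ be pairwise orthogonal subgroups of $A$ whose union contains $\Spec f$. Then one of the $B_j$ equals $A$ and the others are zero.
\end{lemma}
\begin{proof}
Some $B_j$ meets $\Spec f$; call it $B$. Then $B\neq0$ and $\Spec f\subset B\cup B^\perp$. The subgroup $I=B\cap B^\perp$ is isotropic and orthogonal to $\Spec f$. By \eqref{eigen}, $f$ is $I$-invariant on all of $S$, so $I$ is removable. Minimality gives $I=0$, whence $A=B\oplus B^\perp$.

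Each nonzero $f^x$ is invariant under $B^\perp$ or under $B$. So for a fixed $s\in S$ and all $b\in B$, $b'\in B^\perp$,
$$f(s+b+b')=f(s+b)+f(s+b')-f(s).$$
The same identity holds for $q$, by \eqref{quad}. Thus $X$ is a sum of profiles over $B$ and $B^\perp$. As $X$ is prime, $B^\perp=0$. Hence $B=A$, and the other $B_j$, which lie in $B^\perp$, vanish.
\end{proof}

\begin{proposition}\label{pairing}
If the profile \eqref{factor} is null, then $\{1,\dots,n\}$ can be partitioned into pairs $\{k,l\}$ with $X_k\sim-X_l$.
\end{proposition}
\begin{proof}
Write $X_k=(S_k,q_k,f_k)$, with group $A_k$, and let $A$ be the orthogonal sum of the $A_k$. Let $H\subset A$ be a metabolizer and $T$ an $H$-orbit on which $q=\sum q_k$ and $f=\sum f_k$ vanish. By lemma \ref{project} and minimality,
\begin{equation}\label{meet}
H\cap A_k=0\qquad\mbox{for }k\ge1.
\end{equation}

View each $f_k^x$ as a function on $S_0\times\dots\times S_n$. Then
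$$f=\mbox{constant}+\sum_{k\ge1}\;\sum_{x\in\Spec f_k}f_k^x .$$
The restriction of $f_k^x$ to $T$ is nowhere zero, and it transforms under $H$ by the character $e^{2\pi i\lambda(x,\cdot)}$. Since $H=H^\perp$, two elements of $A$ give the same character of $H$ if and only if their difference lies in $H$. By \eqref{meet}, the character attached to $x\in\Spec f_k$ is nontrivial, and no other element of $A_k$ gives the same one. Now $f$ vanishes on $T$, and distinct characters are linearly independent. So the term $f_k^x$ must be cancelled by terms from other summands: there are $l\ge1$ with $l\ne k$ and $y\in A_l$ such that $x-y\in H$.

In other words, if for distinct $k,l\ge1$ we put
$$B_{kl}=A_k\cap(A_l+H),$$
then $\Spec f_k\subset\bigcup_{l\ne k}B_{kl}$. For fixed $k$ these subgroups are pairwise orthogonal. Indeed, let $k,l,l'$ be distinct, and suppose that $x-y$ and $x'-y'$ lie in $H$, where $x,x'\in A_k$, $y\in A_l$ and $y'\in A_{l'}$. Then
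$$0=\lambda(x-y,x'-y')=\lambda(x,x').$$
By lemma \ref{spectrum} there is exactly one $l=l(k)$ with $B_{kl}\ne0$, and for it $B_{kl}=A_k$. By \eqref{meet}, $B_{kl}\ne0$ implies $B_{lk}\ne0$. So $k\mapsto l(k)$ is an involution without fixed points.

Let $l=l(k)$. Since $B_{kl}=A_k$ and $B_{lk}=A_l$, equation \eqref{meet} shows that $H\cap(A_k\oplus A_l)$ is the graph of an isomorphism $\varphi:A_k\to A_l$. Pick $t=(t_0,\dots,t_n)\in T$. Translating $t$ by $x+\varphi(x)$ keeps it in $T$ and changes only the coordinates $k$ and $l$. Therefore
$$f_k(t_k+x)+f_l(t_l+\varphi(x))\qquad\mbox{and}\qquad q_k(t_k+x)+q_l(t_l+\varphi(x))$$
do not depend on $x\in A_k$. So $t_k+x\mapsto t_l+\varphi(x)$ is a similarity from $X_k$ to $-X_l$.
\end{proof}

Let $P$ be a prime profile. Define its {\em multiplicity} in the sum \eqref{factor} by
$$m_P=\begin{cases}
\#\{k\,|\,X_k\sim P\}-\#\{k\,|\,X_k\sim-P\}\in\Z&\mbox{if }P\not\sim-P,\\[1mm]
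\#\{k\,|\,X_k\sim P\}\in\Z/2&\mbox{if }P\sim-P.
\end{cases}$$

\begin{theorem}\label{unique}
Each $m_P$ is a well-defined homomorphism on $\PP$. Let $P$ range over the primes up to similarity and sign. Then only finitely many $m_P$ are nonzero on a given class. If all of them vanish on the sum \eqref{factor}, then $X_1\oplus\dots\oplus X_n$ is equivalent to a one-point profile.
\end{theorem}
\begin{proof}
The count $m_P$ is additive and changes sign when the profile is negated. If two sums of the form \eqref{factor} are equivalent, their difference is a null sum of the same form. By proposition \ref{pairing} its primes fall into pairs, each of which contributes $0$ to $m_P$. So $m_P$ is a well-defined homomorphism, and the finiteness is clear.

If all the multiplicities vanish, the primes can be arranged in pairs with $X_k\sim-X_l$. The functions $q$ and $f$ of $X_k\oplus X_l$ are constant on the graph of a similarity, so this sum is equivalent to a one-point profile.
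\end{proof}

\subsection{Input from Heegaard Floer theory}
By obstruction \ref{hfobs}, each $m_P$ defines a homomorphism on $\TQ$, which we denote by the same symbol. For these profiles the flat part causes no trouble.

\begin{lemma}\label{point}
If $m_P(Y)=0$ for every prime $P$, then $X(Y)$ is equivalent to the one-point profile with $q=0$ and $f=c$, for some $c\in2\Z$.
\end{lemma}
\begin{proof}
The relation $q\equiv f/2\pmod 1$ holds in $X(Y)$ and passes from $X$ to $X/I$. In any summand of the resulting minimal profile it holds up to a constant. In a flat summand $q$ is therefore constant, so $\lambda=0$ and the group is trivial. Thus $X(Y)$ is equivalent to a sum \eqref{factor} in which $X_0$ is a point. By theorem \ref{unique} it is equivalent to a one-point profile, with values $q_0$ and $c$ say. This means that $d(Y,\cdot)=c$ on an orbit of a subgroup of square root order, and that $q_0\equiv c/2$. Equation \eqref{rho} and lemma \ref{glue}(1) give $c\in2\Z$.
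\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
By obstruction \ref{hfobs}, the unobstructed classes are the kernel $\N$ of $\TQ\to\PP$. Let $Q=\TQ/\N\subset\PP$, a countable group.

Let $Q_0\subset Q$ be the common kernel of the $\Z$-valued multiplicities. The quotient $Q/Q_0$ is a subgroup of a free abelian group, hence is free, so $Q\cong Q_0\oplus Q/Q_0$. All multiplicities vanish on $2Q_0$. By lemma \ref{point}, $2Q_0$ embeds in $2\Z$ and is free. The surjection $Q_0\to2Q_0$ given by doubling therefore splits, and its kernel is a vector space over $\Z/2$. So $Q$ is the direct sum of a free abelian group and a vector space over $\Z/2$.

To see that both have infinite rank, note that if $|H_1(Y;\Z)|$ is a prime $p$, then $X(Y)$ is prime: it is not flat, as $q\equiv f/2$ is not constant. Different values of $p$ give primes which are not similar, even up to sign. If $p\equiv3\pmod4$, a form on $\Z/p$ is not isometric to its negative, so $m_{X(Y)}$ is $\Z$-valued. The lens spaces $L(p,1)$ for these $p$ are thus independent in $Q$. If $p\equiv1\pmod4$, choose $r$ with $r^2\equiv-1\pmod p$. Then $L(p,r)\cong-L(p,r)$, and these lens spaces are independent elements of order $2$ in $Q$.

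Finally, $\TQ$ surjects onto $\Z^\infty$, and this surjection splits.
\end{proof}

The same argument shows that any $Y$ for which $|H_1(Y;\Z)|$ is a prime congruent to $3$ modulo $4$ generates a $\Z$ summand of $\TQ$, because $m_{X(Y)}(Y)=1$.

\subsection{Input from lattice theory}\label{lattinput}
To prove theorem \ref{summand} we show that the profiles of the members of $\mathcal B$ are prime and distinct. We keep the notation of section \ref{floer}. Lens spaces are the manifolds $Y_L$ for 2-bridge links $L$, which are prime and alternating.

\begin{lemma}\label{distinct}
If $L$ and $L'$ are nonsplit alternating links and $X(Y_L)\sim X(Y_{L'})$, then $Y_L\cong Y_{L'}$ as oriented manifolds.
\end{lemma}
\begin{proof}
Let $C,F$ and $C',F'$ be the Goeritz lattices, and suppose that $d_C=d_{C'}+c$ under the similarity. Its graph is an orbit in $S_{C\oplus F'}$ on which $d_{C\oplus F'}=c$. So $c\le0$ by lemma \ref{glue}(2). The same argument for $C'\oplus F$ gives $c\ge0$. Thus the similarity is an isomorphism, and theorem \ref{alt} applies.
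\end{proof}

\begin{proposition}\label{indecomposable}
If $L$ is a prime nonsplit alternating link, then $X(Y_L)$ is not a sum of two profiles over nonzero groups.
\end{proposition}
\begin{proof}
We first recall why $C$ is not an orthogonal sum of nonzero sublattices. Since $L$ is prime, its Tait graph $G$ has no cut vertex. Suppose that a vertex satisfies $v=x+y$ with $x\cdot y=0$. Across each edge the increments of $x$ and $y$ add up to $0$ or $\pm1$, so their product is at most $0$. These products sum to $x\cdot y$, so they all vanish. Then $x$ and $y$ are constant on the connected graph $G-v$. They are thus multiples of $v$, and one of them is zero. Hence in any orthogonal splitting of $C$ each vertex lies in one summand. Adjacent vertices are not orthogonal, so they all lie in the same one.

Now suppose that $X=X(Y_L)\cong X_1\oplus X_2$ with $A_1,A_2\ne0$. Let $C'$ and $F'$ be second copies of $C$ and $F$, and put $\Lambda=C\oplus C'\oplus F\oplus F'$. This lattice has rank $2n$ and profile $X\oplus X\oplus-X\oplus-X$. The function $d_\Lambda$ vanishes on
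$$T=\big\{\big((s_1,s_2),(t_1,t_2),(s_1,t_2),(t_1,s_2)\big)\,\big|\,s_i,t_i\in S_i\big\},$$
which is an orbit of the subgroup $H$ given by the same formula with $s_i,t_i\in A_i$. By lemma \ref{glue}, $\Lambda$ lies in a lattice $U$ with an orthonormal basis $u_1,\dots,u_{2n}$. By \eqref{primitive}, both $C\oplus C'$ and $F\oplus F'$ are primitive in $U$.

Say that $u_j$ {\em meets} a sublattice if it is not orthogonal to it. Every $u_j$ meets $C$ or $C'$, since otherwise it would be a vector of norm $1$ in $F\oplus F'$. If $u_j$ meets $C$, then the integers $u_j\cdot v$, for $v$ a vertex of $G$, are not all zero and add up to zero by \eqref{trace}. Their squares therefore add up to at least $2$. The same holds for $C'$. Summing over the vertices of both copies of $G$, we also have
$$\sum_{j=1}^{2n}\sum_v(u_j\cdot v)^2=\sum_v v\cdot v=4n.$$
It follows that each $u_j$ meets exactly one of $C$ and $C'$. In the same way it meets exactly one of $F$ and $F'$.

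Let $\pi$ be the orthogonal projection onto the span of those $u_j$ which meet $F$. It preserves $U$, is the identity on $F$ and is zero on $F'$. Being self-adjoint, it also preserves $U\cap(F\oplus F')^\perp=C\oplus C'$. For $x\in C$, the vector $\pi x$ is a combination of basis vectors meeting $C$. It is thus orthogonal to $C'$ and lies in $C$. So $C=\pi C\oplus(1-\pi)C$, and by the first paragraph $\pi$ is either the identity or zero on $C$.

Suppose it is the identity. Take an element of $H$ with $s_2\ne0$ and $s_1=t_1=t_2=0$. It lifts to $x+y\in U$ with $x\in C^*\setminus C$ and $y\in(F')^*$. Then $x=\pi(x+y)\in U$, contradicting the primitivity of $C\oplus C'$. If instead $\pi$ is zero on $C$, take $s_1\ne0$ and $s_2=t_1=t_2=0$. Now $y\in F^*$, and $x=(1-\pi)(x+y)\in U$ gives the same contradiction.
\end{proof}

\begin{lemma}\label{minimal}
The profile of each member $Y$ of $\mathcal B$ is minimal.
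\end{lemma}
\begin{proof}
If $I$ is isotropic, then $|I|^2$ divides $|A|$. This settles the case of square-free determinant.

Let $Y$ be a reduced lens space. For the standard 2-bridge diagram, $C$ and $F$ are, up to sign, the lattices of the linear plumbings bounded by $Y$ and $-Y$. We use the following consequence of Lisca's work, proved in \cite[Proposition 3.3 and Lemma 3.4]{acp}: in every embedding of $C\oplus F$ into a standard lattice $\Z^n$ of the same rank, $C$ is the orthogonal complement of $F$.

Let $I$ be removable for $X=X(Y)$. In $X\oplus-X\cong X(C\oplus F)$, the function $d$ vanishes on
$$\{(s,s+i)\,|\,s\in S_I,\ i\in I\}.$$
This is an orbit of $H=\{(a,a+i)\,|\,a\in I^\perp,\ i\in I\}$, which has order $|A|$. Lemma \ref{glue} embeds $C\oplus F$ in $U\cong\Z^n$. By \eqref{primitive}, $C$ has index $|I|$ in the orthogonal complement of $F$ in $U$. Hence $I=0$.
\end{proof}

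\begin{proof}[Proof of theorem \ref{summand}]
Let $Y\in\mathcal B$. Since $H_1(Y;\Z)\ne0$, the profile $X(Y)$ is not flat. It is prime by proposition \ref{indecomposable} and lemma \ref{minimal}. By lemma \ref{distinct}, applied also to mirror images, the profiles of distinct members are not similar up to sign, and $X(Y)\sim-X(Y)$ if and only if $Y\cong-Y$. In the latter case $2[Y]=0$ in $\TQ$. So
$$[Z]\longmapsto\sum_{Y\in\mathcal B}m_{X(Y)}(Z)\,[Y]$$
is a well-defined homomorphism from $\TQ$ to the subgroup generated by $\mathcal B$. For $Y,Y'\in\mathcal B$, the multiplicity $m_{X(Y)}(Y')$ is $1$ if $Y=Y'$ and $0$ otherwise. Hence this homomorphism is a retraction, and the only relations among the members are $2[Y]=0$ for $Y\cong-Y$.
\end{proof}

\subsection{Input from Casson-Gordon theory}
By obstruction \ref{cgobs} and theorem \ref{unique}, each prime profile $P$ gives a homomorphism $K\mapsto m_P(X_p(K))$ on $\Ctop$. It remains to supply knots on which these can be evaluated.

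\begin{proof}[Proof of theorem \ref{top}]
We take $p=3$. Let $R$ be the right-handed trefoil with its genus one Seifert surface, viewed as a disk with two bands. Let $\eta$ be a small circle around one band. The lift $\tilde\eta$ generates $H_1(Y_R;\Z)\cong\Z/3$. For $n\ge0$, let $R_n$ be obtained by tying a connected sum of $n$ right-handed trefoils into this band, as in property (iii) of section \ref{casson}. All the $R_n$ have the same Seifert form as $R_0=R$, so
$$K_n=R_n\#-R$$
is algebraically slice.

The trefoil has signature $-2$ at $e^{\pm2\pi i/3}$. The profiles $P_n=X_3(R_n)$ therefore all have the same group $\Z/3$ and the same function $q$, while
$$f_{R_n}(0)=0,\qquad f_{R_n}(\pm1)=f_R(\pm1)-4n.$$
At most one of them is flat, and the others are prime. Let $M$ be the infinite set of $n\ge1$ for which $P_n$ is prime.

No $P_n$ is similar to any $-P_{n'}$, since a form on $\Z/3$ is not isometric to its negative. A similarity from $P_n$ to $P_{n'}$ has the form $a\mapsto\pm a+b$. It changes $q$ by $\pm\lambda(a,b)+q(b)$, which is constant only if $b=0$. It then preserves $f$ exactly, because $f(0)=0$. Comparing $f(1)+f(-1)$ gives $n=n'$.

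So for $n\in M$ the multiplicity $m_{P_n}$ is $\Z$-valued. For $n'\in M$ its value on $X_3(K_{n'})$, whose class is $[P_{n'}]-[P_0]$, is $1$ if $n=n'$ and $0$ otherwise. These multiplicities define a homomorphism $\Ctop\to\bigoplus_{n\in M}\Z$ which carries the $K_n$, $n\in M$, to the standard basis. Hence these knots freely generate a direct summand.
\end{proof}

\vskip3mm
We end by noting what remains open. Our arguments give no information about the subgroup $\N$, and they construct no slice or ribbon disks. In particular they do not exclude torsion of order greater than two in $\TQ$ or $\C$. For alternating links there is a precise prediction. If $Y_L$ is unobstructed, lemma \ref{glue} embeds each Goeritz lattice in a standard lattice so that every class of characteristic vectors has a representative with all entries $\pm1$. Greene and Owens \cite{go} call such lattices {\em cubiquitous}, and conjecture that $Y_L$ then bounds a rational homology ball. Theorem \ref{summand} confirms this for connected sums of links of square-free determinant. By theorem \ref{main}, the full conjecture would imply that the double covers of all nonsplit alternating links generate a subgroup of $\TQ$ isomorphic to $\Z^\infty\oplus(\Z/2)^\infty$.

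\end{document}
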